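\documentclass[10pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{subsection}
\newtheorem*{main}{Main Theorem}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\def\bA{\mathbf A}\def\bK{\mathbf K}\def\bE{\mathbf E}\def\bO{\mathbf O}
\def\bP{\mathbf P}\def\bV{\mathbf V}\def\DD{\mathbb D}\def\LL{\mathbb L}
\def\Gm{\mathbb G_m}\def\sD{\mathsf D}\def\sP{\mathsf P}\def\sK{\mathsf K}
\def\cA{\mathcal A}\def\cF{\mathcal F}\def\cH{\mathcal H}\def\cM{\mathcal M}
\def\cT{\mathcal T}\def\cV{\mathcal V}\def\cW{\mathcal W}\def\eps{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Pro}{Pro}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Fun}{Fun}
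\DeclareMathOperator{\Div}{Div}\DeclareMathOperator{\Car}{Car}
\DeclareMathOperator{\Kos}{Kos}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Aut}{Aut}

\title{The Nottingham group is of type $FP_\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $k$ be a finite field of characteristic $p$. We prove that the group of
automorphisms of $k[[t]]$, and in particular the Nottingham group, has finite
continuous mod $p$ cohomology in every degree. There is no restriction on $p$.
The proof filters the bar complex by diagonals and graphs of Frobenius. This
reduces the problem to a finiteness theorem on the formal disc, which we obtain
by degenerating Artin--Schreier covers to the Frobenius morphism.
\end{abstract}

\tableofcontents
\addtocounter{section}{-1}

\section*{Introduction}

\paragraph{The result.}
Let $k$ be a finite field of characteristic $p$. For $m\ge2$ let
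$G_m=t+t^mk[[t]]$, a pro-$p$ group under substitution. The group $G=G_2$ is the
\emph{Nottingham group}, see \cite{Ca} for a survey. A pro-$p$ group is of type
$FP_n$ if and only if its continuous cohomology with coefficients in
$\mathbb F_p$ is finite in degrees $\le n$. Type $FP_1$ means finitely generated
and type $FP_2$ means finitely presented. We show that $G$ has all of these
properties.

\begin{main}
Let $n\ge1$.
\begin{itemize}
\item[(a)] There is an integer $\kappa=\kappa(k,n)$ such that the restriction
$H^n(G_m,\mathbb F_p)\to H^n(G_{\kappa m},\mathbb F_p)$ is zero for all $m\ge2$.
\item[(b)] $H^n(U,\mathbb F_p)$ is finite for every open subgroup
$U\subset\Aut k[[t]]$. In particular $G$ is of type $FP_\infty$.
\end{itemize}
\end{main}

\paragraph{Relation to earlier work.}
Finite generation of $G$ is classical. Ershov \cite{Er} proved that $G$ is
finitely presented for $p>2$. We know of no published finiteness result in
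degree $3$ or higher.

In characteristic $0$ the counterpart of $G$ is the Lie algebra
$t^2\mathbb C[[t]]\partial_t$. Its cohomology was computed by Goncharova
\cite{Go} and is finite-dimensional in each degree. Feigin, Kanel-Belov and
Khoroshkin \cite{FKK} derive such finiteness, in any number of variables, from
the Noetherian property of modules of tensor fields. That property fails in
characteristic $p$: the kernels of the iterates of the Cartier operator form an
infinite ascending chain in $\Omega^1=k[[t]]dt$. Accordingly, a single cocycle
$\omega$ of $G$ with values in $\Omega^1$ gives infinitely many scalar cocycles
$\operatorname{Res}(t^{-p^s}\omega)$. Controlling these is the main difficulty.

\paragraph{Method of proof.}
The local part of the argument concerns the $\Omega^1$-valued classes which are
defined algebraically on the formal disc. Theorem \ref{thm:local} says that, once
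the Cartier operator is inverted, they form a finite-dimensional space in each
degree. The reason is that the trace of such a class along a split cover of degree
$p$ is zero, while its trace along Frobenius is its Cartier transform. The curves
$y^p+\eps y=f(t)$ connect the two covers, and the singular members of this family
contribute a bounded error.

The global part uses a diagonal filtration. This device goes back to Gelfand and
Fuks \cite{GF} and is now usually formulated on the Ran space \cite{BD}. Hennion
and Kapranov \cite{HK} made it work for algebraic vector fields in characteristic
$0$, treating completions along diagonals as pro-objects in the manner of Deligne
\cite{De} and proving convergence by a connectivity estimate. We use this
technique for chains on finite $p$-groups, and prove the version we need from
scratch. Two features are special to our setting. The graphs of the powers of
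Frobenius have to be counted among the diagonals. And the group law has infinite
differential order, so we work with the quotients $G_{\theta L}/G_{CL}$, where
$\theta$ and $C$ are fixed and $L\to\infty$.

We do not estimate $\kappa$ or the Betti numbers, and we do not treat power
series in several variables.

\paragraph{Organization of the paper.}
Section \ref{sec:local} proves the local finiteness theorem. In Section
\ref{sec:kernels} we apply it to the cohomology of Frobenius kernels. Section
\ref{sec:diag} constructs the diagonal filtration and expresses the homology of
its layers through that cohomology. The Main Theorem is proved in Section
\ref{sec:main} by induction on $n$.

\section{Notations and conventions}
\numberwithin{equation}{section}

\paragraph{Basic notations.}
We write $k=\mathbb F_q$, $q=p^e$. Schemes and vector spaces are over $k$, and
omitted coefficients are $k$. The superscript $(i)$ is the twist by the
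$p^i$-Frobenius, $\partial^{(j)}$ is the $j$th Hasse derivative, and $\Sigma_j$ is
the symmetric group. For cohomology of affine group schemes, including Shapiro's
lemma and the Hochschild--Serre spectral sequence, see \cite[I.4, I.6]{Ja}.

\paragraph{Vector groups.}
For a vector space $U$, let $\bV_r(U)$ be the additive group scheme
$\Spec\Sym(U)/(u^{p^r}:u\in U)$. By \cite[I.4.27]{Ja}, for $b\ge1$ the space
$H^b(\bV_r(U))$ is, naturally in $U$, a finite sum of tensor products of spaces
\begin{equation}\label{eq:vector}
(\Lambda^dU)^{(i)},\quad(\Sym^dU)^{(i)},\qquad i\le r,
\end{equation}
where in each product the sum of the $d$'s lies between $1$ and $b$. In
particular it is concentrated in polynomial degrees $\le bp^r$.

\paragraph{Pro-objects.}
The pro-objects of a small abelian category form an abelian category with all
limits. Cofiltered limits in it are exact, and a morphism from a cofiltered limit
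to a constant object factors through one of the terms \cite[\S6.1, \S8.6]{KS}. We
call a direct system \emph{negligible} if each term is killed by some transition
map.

\section{Local classes on the formal disc}\label{sec:local}
\numberwithin{equation}{subsection}

\subsection{The automorphism group and its modules}

\paragraph{The groups.}
Let $\DD$ be the formal disc with coordinate $t$. Its automorphism group
ind-scheme $\bA$ consists of the series $g=t+\sum_{i\ge0}u_it^i$ with $u_0$
nilpotent and $1+u_1$ invertible. We use the affine subgroup schemes
\[
\bA^s=\{u_0^{p^s}=0\},\qquad \bK_s=\{u_i^{p^s}=0\text{ for all }i\},\qquad
\bE_s=\{t+u_0:\ u_0^{p^s}=0\}.
\]
Thus $\bA^s$ is the stabilizer of the origin of $\DD^{(s)}$, the subgroup $\bK_s$
is the $s$th Frobenius kernel, and $\bA^s/\bK_r\simeq\bA^{s-r}$ for $r\le s$.

\paragraph{Modules.}
An \emph{$\bA$-module} is a vector space with compatible rational actions of all
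the $\bA^s$. The dilations of $\DD$ grade it by \emph{weights}. We normalize so
that $t$ has weight $-1$ and $u_i$ has weight $i-1$. The translations make it a
graded module over the divided power algebra $\sD=\bigoplus_jk\partial^{(j)}$,
with $\partial^{(j)}$ of weight $j$. The subgroup $\bE_s$ corresponds to the
subalgebra $\sD_s$ spanned by the $\partial^{(j)}$, $j<p^s$.

A finite-dimensional $\bA^s$-module $M$ gives an equivariant bundle on
$\bA/\bA^s=\DD^{(s)}$ with fibre $M^*$. The continuous dual of its space of
sections is an $\bA$-module $\Ind_sM=\sD\otimes_{\sD_s}M$. The functor $\Ind_s$ is
exact and $\Hom_\bA(\Ind_sM,N)=\Hom_{\bA^s}(M,N)$. Since $\bK_s$ acts on the
bundle fibrewise,
\begin{equation}\label{eq:inv}
(\Ind_sM)^{\bK_s}=\Ind_s(M^{\bK_s}).
\end{equation}
Let $\omega_s$ be the cotangent line to $\DD^{(s)}$ at the origin, a character of
$\bA^s$ of weight $-p^s$. The module $\LL_s=\Ind_s\omega_s^{-1}$ is dual to the
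$1$-forms on $\DD^{(s)}$ and has weights $p^s,2p^s,3p^s,\dots$. The Cartier
operator identifies $\LL_{s+1}$ with the part of $\LL_s$ in weights divisible by
$p^{s+1}$. Hence $\LL_s^{\bK_r}=\LL_r$ for $r\ge s$.

\paragraph{Local classes.}
Shapiro's lemma and the Cartier operator give, for an $\bA$-module $M$, maps
\[
\Car\colon H^n(\bA^s,M\otimes\omega_s)\longrightarrow
H^n(\bA^{s+1},M\otimes\omega_{s+1}).
\]
They are the traces along the finite flat morphism $B\bA^s\to B\bA^{s+1}$. For
$n=0$ we get the restriction $\Hom_\bA(\LL_s,M)\to\Hom_\bA(\LL_{s+1},M)$. Put
\[
\cA^n=\varinjlim_{s,\ \Car}H^n(\bA^s,\omega_s).
\]

\begin{thm}\label{thm:local}
The space $\cA^n$ is finite-dimensional for every $n$.
\end{thm}

The proof occupies the rest of this section.

\subsection{Modules of finite height}

\begin{defi}
A graded $\sD$-module has \emph{height $\le h$} if it has an exhaustive increasing
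filtration by graded submodules with quotients of the form
$\sD\otimes_{\sD_h}M'$.
\end{defi}

\begin{lem}\label{lem:height}
Let $M$ be a graded $\sD$-module.
\begin{itemize}
\item[(a)] If $M$ has height $\le h$, then so does its tensor product with any
graded $\sD$-module, and $M^{(i)}$ has height $\le h+i$.
\item[(b)] Suppose that $M$ is a graded module over $k[x_1,\dots,x_d]^{\Sigma_d}$,
$d\ge1$, supported at the origin and equivariant for the simultaneous translation
of the $x_i$. Then $M$ has height $\le h$, where $p^h$ is the exact power of $p$
dividing $d$.
\item[(c)] If $M$ has height $\le h$ and $s\ge h$, then for every weight $w$
\[
\dim H^b(\bE_s,M)_w\ \le\ \dim H^b(\bE_h)\cdot\dim M_{\le w-p^s+(b+1)p^h}.
\]
\end{itemize}
\end{lem}

\begin{proof}
Part (a) follows from the projection formula and the definition.

(b) Restriction to the diagonal maps the symmetric polynomials onto $k[\xi]$,
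where $\xi=x^{p^h}$. Filtering $M$ by the annihilators of the powers of the
kernel, we may assume that $M$ is a torsion $k[\xi]$-module. Then
$[\partial^{(j)},\xi]=\pm\partial^{(j-p^h)}$, the right side being zero for
$j<p^h$. So $M'=\ker\xi$ is a $\sD_h$-module and
$M=\bigoplus_j\partial^{(jp^h)}M'$ is induced from it.

(c) We may assume $M=\sD\otimes_{\sD_h}M'$. The algebra $\sD$ is free over $\sD_s$
on the $\partial^{(jp^s)}$, and induction from $\sD_h$ to $\sD_s$ is coinduction
shifted by the weight $p^s-p^h$. Thus $H^b(\bE_s,M)$ is the sum, over $j\ge1$, of
copies of $H^b(\bE_h,M')$ shifted by $jp^s-p^h$. Weight by weight, the dimension
of $H^b(\bE_h,M')$ is at most that of $H^b(\bE_h)\otimes M'$. The weights of
$H^b(\bE_h)$ are $\ge-bp^h$ by \eqref{eq:vector}.
\end{proof}

\begin{cor}\label{cor:bounded}
Let $M$ be an $\bA$-module of finite height with all $M_{\le w}$
finite-dimensional. Then $\dim H^n(\bA^s,M\otimes\omega_s)$ is bounded as
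$s\to\infty$.
\end{cor}

\begin{proof}
The quotient $Y=\bA^s/(\bE_s\rtimes\Gm)\simeq\Spec k[u_2,u_3,\dots]$ does not
depend on $s$. Resolve $k$ by the modules $k[Y]^{\otimes(a+1)}$, $a\ge0$.
Shapiro's lemma gives a spectral sequence converging to the cohomology in
question, with $E_1^{a,b}=H^b(\bE_s,M\otimes k[Y]^{\otimes a})_{p^s}$. The weights
of $k[Y]$ are non-negative and have finite multiplicities. Now apply parts (a)
and (c) of Lemma \ref{lem:height}.
\end{proof}

\subsection{Degeneration of Artin--Schreier covers}

\paragraph{Two families.}
Let $\bO$ be the additive group scheme of series $f=\sum_{i\ge0}f_it^i$. The
coordinate $f_i$ has weight $i$. Over $V=\mathbb A^1\times\bO$, with coordinates
$(\eps,f)$, consider the finite flat cover
\[
X\longrightarrow\DD,\qquad X:\ y^p+\eps y=f(t).
\]
The formal curve $X$ is smooth over $V^\circ=\{\eps\ne0\}\cup\{f_1\ne0\}$. The
group $\bP_s=(\bA^s\times\Gm)\ltimes\bO$ of transformations
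$(t,y)\mapsto(g(t),\lambda y+h(t))$ acts on the family. Here $h$ sends $f$ to
$f+h^p+\eps h$, and $\lambda$ multiplies $h,\eps,f$ by
$\lambda,\lambda^{p-1},\lambda^p$.

The second family is $V'=\bO$, with the open subset $V'^\circ=\{f_1\ne0\}$. The
group $\bP'_s=(\bA^{s+1}\times\Gm)\ltimes\bO$ acts on it by substitutions, by
$f\mapsto\lambda f$ and by $f\mapsto f+h(t^p)$.

\begin{lem}\label{lem:supports}
For fixed $n$, the dimensions of the cohomology spaces with supports
\[
H^n_{V\setminus V^\circ}([V/\bP_s],\omega_s),\qquad
H^n_{V'\setminus V'^\circ}([V'/\bP'_s],\omega_{s+1})
\]
are bounded as $s\to\infty$.
\end{lem}

\begin{proof}
For $m\ge2$ prime to $p$, let $V_m\subset V$ be given by $\eps=0$ and $f_i=0$ for
$i<m$, $p\nmid i$. These closed sets are invariant, because the translations in
$\bA^s$ are nilpotent. The largest of them is $V\setminus V^\circ$. The local
cohomology of $\mathcal O_V$ along $V_m$ is concentrated in the degree equal to
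the codimension of $V_m$, which tends to infinity with $m$. Let $\delta_m$ be this
local cohomology with $f_m$ inverted. By the Cousin spectral sequence it is enough
to bound $H^i(\bP_s,\delta_m\otimes\omega_s)$ for fixed $i$ and $m$.

Filter $\delta_m$ by the order of the pole in $\eps$. By Hochschild--Serre it
suffices to show that each $\bA$-module $M=H^b(\bO,\gr\delta_m)^{\Gm}$ satisfies
the assumptions of Corollary \ref{cor:bounded}. On $\gr\delta_m$ the group $\bO$
acts through $f\mapsto f+h^p$. The kernel of this action is the Frobenius kernel
$\bO_1$, and $\bO/\bO_1$ acts freely with quotient $\Spec k[f_i:p\nmid i]$. Hence
\[
M=\bigl(\eps^{-1}k[\eps^{-1}]\otimes\bar\delta_m\otimes H^b(\bO_1)\bigr)^{\Gm},
\]
where $\bar\delta_m$ has the basis
\[
f_m^{\,l}\prod_{i<m,\ p\nmid i}(f_m/f_i)^{c_i}\prod_{i>m,\ p\nmid i}(f_i/f_m)^{c_i}
\]
with $l\in\mathbb Z$, $c_i\ge1$ for $i<m$ and $c_i\ge0$ for $i>m$. This monomial
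has weight $ml+\sum c_i|i-m|$. Its product with $\eps^{-j}$ and with a class of
polynomial degree $d\le pb$ is $\Gm$-invariant only if $pl+d=(p-1)j$. So $l\ge-b$,
and $j$ is determined by $l$ and $d$. The weights of $H^b(\bO_1)$ are non-negative
and have finite multiplicities. Therefore all $M_{\le w}$ are finite-dimensional.

The coefficient of $t^{m-1}$ in $df/dt$ is invertible on $\bar\delta_m$, and the
lower coefficients are locally nilpotent. So the coefficients of the Weierstrass
polynomial of $df/dt$, which has degree $m-1$, act locally nilpotently on
$\bar\delta_m$ and on $M$. This action is equivariant under translations, and $M$
has finite height by Lemma \ref{lem:height}(b).

The proof for $V'$ is the same. There $\eps$ is absent and $\bO$ acts freely, so
that $b=l=0$.
\end{proof}

\paragraph{Proof of Theorem \ref{thm:local}.}
Let $\widetilde V\to V^\circ$ be the fibre of $X^{(s)}\to\DD^{(s)}$ over the
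origin. It is finite flat of degree $p$. A smooth formal curve, completed along
the preimage of a section of its $s$th twist, is a form of $\DD$ with the origin
of $\DD^{(s)}$ marked. We get a morphism $[\widetilde V/\bP_s]\to B\bA^s$, which
pulls $\omega_s$ back to the restriction of $\Omega^1_{X^{(s)}/V^\circ}$. Pullback
followed by the trace of $1$-forms defines
\[
\tau\colon H^n(\bA^s,\omega_s)\longrightarrow H^n([V^\circ/\bP_s],\omega_s).
\]

Suppose that $\tau(x)$ extends to $[V/\bP_s]$. All coordinates on $V$ and on the
subgroup $\bO$ have $\lambda$-degrees of the same strict sign. So the cohomology
of $[V/\bP_s]$ with coefficients in $\omega_s$ is that of $\bA^s$. It is therefore
detected at the point $(\eps,f)=(-1,0)$, which is fixed by $\bA^s$. At this point
$X$ is a disjoint union of $p$ copies of $\DD$, so $\tau(x)$ restricts to $px=0$.
Hence $\tau(x)=0$. This shows that the image of $\tau$ embeds into
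$H^{n+1}_{V\setminus V^\circ}$. By Lemma \ref{lem:supports}, $\ker\tau$ has
bounded codimension.

Next, $f\mapsto(0,\sum f_i^pt^i)$ and $(g,\lambda,h)\mapsto(g^{(1)},\lambda,h)$
define a morphism
\[
[V'^\circ/\bP'_s]\longrightarrow[V^\circ/\bP_s].
\]
The map $t\mapsto(t^p,f(t))$ identifies the Frobenius cover $\DD\to\DD^{(1)}$ with
the pullback of $X\to\DD$, equivariantly. Traces commute with base change, and the
trace of Frobenius is the Cartier operator. So for $x\in\ker\tau$ the class
$\Car(x)$ vanishes on $[V'^\circ/\bP'_s]$, and its pullback to $[V'/\bP'_s]$ comes
from $H^n_{V'\setminus V'^\circ}$. Pullback to $[V'/\bP'_s]$ is injective, as
$\bA^{s+1}$ fixes $f=0$. By Lemma \ref{lem:supports} again, $\Car(\ker\tau)$ has
bounded dimension.

Thus the maps $\Car$ have bounded rank, and $\cA^n$ is finite-dimensional.\qed

\section{Cohomology of Frobenius kernels}\label{sec:kernels}

\subsection{Towers}

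\begin{defi}
A \emph{tower} is a sequence $P=(P_a)_{a\ge0}$ of $\bA$-modules with commuting
morphisms $\varphi\colon P_a^{(e)}\to P_{a+1}$ and $\rho\colon P_{a+1}\to P_a$,
such that $\rho$ is locally nilpotent on $P_\infty=\varinjlim_\varphi P_a$.
\end{defi}

We work modulo the towers with $P_\infty=0$. So we may replace $P_a$ by its image
in $P_\infty$, and statements such as ``$\rho$ is nilpotent on $P$'' refer to
$P_\infty$. A subtower generated by finitely many elements is, as a subspace of
$P_\infty$, a finitely generated $\bA$-submodule of some $P_a$.

Let $U_n$ be the span of variables $u_i^\alpha$, where $i\ge0$ and
$1\le\alpha\le n$. Put
\[
I_n=\bigoplus_{d\ge1}\Sym^dU_n,\qquad
\hat I_n^{\,d}=\prod_{d'\ge d}\Sym^{d'}U_n,\qquad\hat I_n=\hat I_n^{\,1}.
\]
The group law of $\bA$ makes $\hat I_\bullet$ a cosimplicial algebra, filtered by
the $\hat I_\bullet^{\,d}$. Conjugation by translations acts on it by
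$\partial^{(j)}u_i^\alpha=\binom{i+j}{j}u_{i+j}^\alpha$. For $n\ge1$ we have two
towers
\[
\sP^n_a=H^n(\hat I_\bullet/\hat I_\bullet^{\,q^a}),\qquad \sK^n_a=H^n(\bK_{ea}).
\]
In both, $\bA$ acts by conjugation, $\varphi$ raises cochains to the $q$th power,
and $\rho$ is restriction.

\begin{lem}\label{lem:interleave}
If $q^c>n+1$, there are morphisms of towers $\sK^n_a\to\sP^n_a$ and
$\sP^n_{a+c}\to\sK^n_a$ whose composites in both orders are $\rho^c$.
\end{lem}

\begin{proof}
The first map is restriction. Filter the cochains of $\bK_{ea}$ by powers of the
augmentation ideal. This filtration is finite in each degree and weight, and the
associated graded complex is that of $\bV_{ea}(U_1)$. By \eqref{eq:vector}, the
$q^{a+c}$th power has no cohomology in degrees $\le n+1$. So dividing by it does
not change $H^n$, and this gives the second map.
\end{proof}

\subsection{Lowest weight modules}

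\begin{lem}\label{lem:chain}
Let $M$ be a finitely generated $\bA$-module. Let $N_1\supset N_2\supset\cdots$ be
submodules such that $\bK_m$ acts trivially on $N_m$ and $0$ is not a weight of
$N_m$ for large $m$. Then there are $m$ and $r$ such that $N_m^{\bK_r}$ is a finite
direct sum of copies of $\LL_r$.
\end{lem}

\begin{proof}
The module $M$ has a finite filtration with quotients $E=\sD v$, where $v$ is an
eigenvector of $\bA^0$, of some weight $w$. Choose $s$ with $p^s>|w|+1$ for all of
these. Let $\eta^{(j)}$ be the divided powers attached to the subgroup
$\{t/(1-zt)\}$. The usual commutation rule in the hyperalgebra of $PGL_2$ gives
\begin{equation}\label{eq:sl2}
\eta^{(j)}\partial^{(\nu-w)}v=\pm\binom{\nu+w-1}{j}\partial^{(\nu-w-j)}v,
\qquad 0\le j\le\nu-w.
\end{equation}
We first claim:

\smallskip\noindent
$(*)$ \emph{If the lowest weight $\nu$ of a subquotient of $M$ is a positive
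multiple of $p^s$, then $\nu$ is a power of $p$.}

\smallskip\noindent
Otherwise let $j$ be the power of $p$ with $j<\nu<pj$. Both $\nu-w$ and $\nu+w-1$
lie in $[j,pj)$. So $\partial^{(j)}\eta^{(j)}$ acts on $E_\nu$ by the nonzero
scalar $\pm\binom{\nu-w}{j}\binom{\nu+w-1}{j}$. It is then invertible on $M_\nu$,
whereas it kills the lowest weight space of the subquotient. This proves $(*)$.

For large $m$ the weights of $N_m$ are positive multiples of $p^m$. Let $E_m$ be
the submodule of $E$ induced by $N_m$, and suppose that no $E_m$ is zero. By $(*)$
the lowest weight space of $E_m$ is spanned by $x=\partial^{(p^i-w)}v$, for some
$i\ge m$. Let $x'$, of weight $p^{i'}>p^i$, be the analogous vector of $E_{m'}$,
where $m'\gg m$. If $w\le0$, then \eqref{eq:sl2} and Lucas' theorem give
$\eta^{(p^{i'}-p^i)}x'=\pm x$, which is impossible since $x\notin E_{m'}$. Hence
$w\ge1$ and
\begin{equation}\label{eq:nonzero}
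\partial^{(p^{i'}-p^i)}x=x'\ne0\quad\text{for arbitrarily large }i'.
\end{equation}
No weight of the kernel of $\Ind_0(kx)\to\LL_i$ is a power of $p$. By $(*)$ this
kernel maps to zero in $E_m$, and we obtain a map $\LL_i\to E_m$. It is injective
by \eqref{eq:nonzero}, because each $\partial^{(jp^i)}$ divides
$\partial^{(p^{i'}-p^i)}$ for large $i'$. The weight spaces of $E$ have dimension
$\le1$, so no weight of the cokernel is a power of $p$. By $(*)$ the cokernel is
zero.

Thus, for large $m$, the module $N=N_m$ is an iterated extension of modules
$\LL_i$. An extension of $\Ind_rM''$ by $\Ind_rM'$ is again of the form
$\Ind_{r'}M'''$ for large $r'$: take for $M'''$ the $\bA^{r'}$-submodule generated
by $M'$ and by lifts of $M''$, and apply the five lemma. By \eqref{eq:inv} we get
$N^{\bK_r}=\Ind_rM_0$ for some $r$ and some finite-dimensional module $M_0$ over
$\bA^r/\bK_r$.

Each weight $\nu$ of $M_0$ gives a subquotient $\Ind_r(k_\nu)$ of $N$. So
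$\nu=p^i$ with $i\ge r$. If $i>r$, the kernel of $\Ind_r(k_\nu)\to\LL_i$ has lowest
weight $p^i+p^r$, contrary to $(*)$. Therefore $M_0$ is concentrated in weight
$p^r$, and is a sum of copies of $\omega_r^{-1}$.
\end{proof}

\subsection{Infinitely divisible classes}

\begin{prop}\label{prop:divisible}
Suppose that $\rho$ is nilpotent on $\sP^i$ for $0<i<n$. Then there is $m_0$ such
that, for every finitely generated subtower $P\subset\sP^n$,
\[
\rho^{m_0}(P\cap\rho^m\sP^n)=0\quad\text{for }m\gg0.
\]
\end{prop}

It will be essential that $m_0$ does not depend on $P$.

\begin{proof}
By Lemma \ref{lem:interleave} we may replace $\sP$ by $\sK$ throughout.

\emph{Step 1: $\rho^m$ kills the weight $0$ part of $\sK^n$ if $q^m>n^2+n$.}
Let $r=ea$ and $s=r+em$. The restriction $H^n(\bK_s)\to H^n(\bK_r)$ factors
through $H^n(\bE_s\ltimes\bK_r)$, via the multiplication map
$\bE_s\ltimes\bK_r\to\bK_s$. Filter the cochains of $\bK_r$ as in Lemma
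\ref{lem:interleave}. It remains to see that $H^{n-b}(\bE_s,H^b(\bV_r(U_1)))$ has
no weight $0$. For $b=0$ its weights are negative. For $b>0$, note that
$\Sym^dU_1$ and $\Lambda^dU_1$ are the graded duals of the spaces of symmetric and
of alternating polynomials. So \eqref{eq:vector} and Lemma \ref{lem:height}(a),(b)
show that $H^b(\bV_r(U_1))$ has height $\le h$ with $p^h\le np^r$. Its weights are
$\ge-np^r$. Now apply Lemma \ref{lem:height}(c).

\emph{Step 2: there is $m_0$ such that, for any morphism $\LL_s\to\sK^n_a$, the
image of $\LL_{s'}$ in $\sK^n_\infty$ is killed by $\rho^{m_0}$ for $s'\gg0$.}
Take the Hochschild--Serre spectral sequences for $\bK_{ea}\subset\bA^s$ with
coefficients in $\omega_s$. Pass to the colimit along $\Car$ and then along
$\varphi$. The result is a spectral sequence with an endomorphism $\rho$ and with
\[
E_2^{i,j}=\varinjlim_a\varinjlim_s
H^i\bigl(\bA^s/\bK_{ea},\,H^j(\bK_{ea})\otimes\omega_s\bigr).
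\]
Its bottom row is $\cA^\bullet$, and its abutment is a colimit of copies of
$\cA^\bullet$. Both are finite-dimensional in each degree, by Theorem
\ref{thm:local}. On the rows $0<j<n$ the operator $\rho$ is nilpotent, by
assumption. Hence $E_2^{0,n}$ has a finite $\rho$-stable filtration, each quotient
of which is finite-dimensional or killed by a power of $\rho$. Since $\rho$ is
locally nilpotent on $E_2^{0,n}$, it is nilpotent. But
$E_2^{0,n}=\varinjlim_a\varinjlim_s\Hom_\bA(\LL_s,\sK^n_a)$, and this colimit is
unchanged when $\sK^n_a$ is replaced by its image in $\sK^n_\infty$.

\emph{Step 3.}
View $P$ as a finitely generated submodule of $\sK^n_a\subset\sK^n_\infty$ and put
$N_m=P\cap\rho^m\sK^n_\infty$. A group scheme acts trivially on its own
cohomology, so $\bK_{e(a+m)}$ acts trivially on $N_m$. By Step 1, Lemma
\ref{lem:chain} applies and gives $N_m^{\bK_r}\simeq\LL_r^{\oplus l}$ for some
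$m,r,l$. By Step 2, $\rho^{m_0}$ kills $N_m^{\bK_{r'}}\simeq\LL_{r'}^{\oplus l}$ for
large $r'$. This submodule contains $N_{m'}$ for $m'\gg0$.
\end{proof}

\section{The diagonal filtration}\label{sec:diag}

\subsection{Asymptotic objects}

\paragraph{The category.}
From now on $L$ runs over the powers of $q$, and $\theta\in q^{\mathbb Z}$. Let
$\cV$ be the abelian category of sequences $(V_L)_{L\gg0}$ of finite-dimensional
vector spaces, two morphisms being identified if they agree for large $L$. We work
in $\Pro\cV$, and all inverse limits and intersections are taken there. For a
vector space $E$ and an object $\cT$, we write $\Hom(E,\cT)$ for the limit of the
$\cT\otimes E_0^*$ over finite-dimensional $E_0\subset E$. Linear conditions on
maps define subobjects of it.

\paragraph{Coherent modules.}
Let $N$ be a finite module over a complete Noetherian local $k$-algebra with
maximal ideal $\mathfrak m$ and residue field $k$. Let $Z$ be a closed subset of
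the spectrum, with ideal $I_Z$. Put
\[
\underline N=\varprojlim_C\,(N/\mathfrak m^{CL}N)_L,\qquad
N(-Z)=\varprojlim_B\,\underline{I_Z^BN}.
\]
By the Artin--Rees lemma both functors are exact. They do not change under
restriction of scalars along a finite local homomorphism. The second one kills
modules supported on $Z$, so it depends only on the restriction of $N$ to the
complement of $Z$. If $Z$ is given as an infinite union of closed sets, $N(-Z)$
means the intersection over the finite subunions.

\paragraph{Test objects.}
Let $T_j=k[[x_1,\dots,x_j]]$. Let $\Delta$ be the union of the divisors
\[
x_i=0,\qquad x_i=x_l^{q^a}\quad(i\ne l,\ a\ge0),
\]
and put $\cT_j=T_j(-\Delta)$. The Hasse derivatives make $\cT_j$ a module over
$\sD^{\otimes j}$. We write $\Hom_\sD$ for $\sD^{\otimes j}$-linear maps. The
substitution $F_i\colon x_i\mapsto x_i^q$ also acts on $\cT_j$. So does the
multiplication by $x_i^{\theta L}$, which is a $\sD^{\otimes j}$-linear
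monomorphism because $L\to\infty$.

\begin{lem}\label{lem:test}
(a) The functor $\Hom_\sD(-,\cT_j)$ is exact.

(b) $F_i$ maps $\cT_j$ isomorphically onto the common kernel of the
$\partial_i^{(b)}$, $0<b<q$.
\end{lem}

\begin{proof}
(a) This functor is the cofiltered limit of the functors of
$\sD_s^{\otimes j}$-linear maps. As a $\sD_s^{\otimes j}$-module, $\cT_j$ is the
limit of the objects $f^{p^s}\underline{T_j}\simeq\underline{T_j}$, where $f$ runs
over the products of equations of components of $\Delta$. In turn,
$\underline{T_j}$ is the limit of the $T_j/(x_1^{CL},\dots,x_j^{CL})$. These are
free, hence injective, over $\sD_s^{\otimes j}$.

(b) The corresponding statement for $T_j$ is an exact sequence of finite modules
over $F_i(T_j)$. The finite map $F_i$ permutes the components of $\Delta$, so we
may apply the exact functor $N\mapsto N(-\Delta)$.
\end{proof}

\paragraph{Chains.}
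Give the coefficient of $t^i$ in $g\in G_m$ the weight $i-1$. Let
$\Fun_{\le w}(G_m^n)$ be the space of $k$-valued functions given by polynomials of
weight $\le w$ in these coefficients. The group law is homogeneous, so these
spaces form a cosimplicial space. We get simplicial objects
\[
\cM_\theta=\varprojlim_{B,C}\,
\bigl(\Fun_{\le CL}(G_{\theta L+B}^\bullet)^*\bigr)_L,
\]
which form a direct system as $\theta\to0$. We think of their elements as
measures.

\subsection{Moments}

For $b\in I_n$ and $v\in k[[t]]^n$, let $b(v)\in k[[t]]$ be the result of the
substitution $u_i^\alpha\mapsto\partial^{(i)}v^\alpha$. Then
\begin{equation}\label{eq:jets}
(\partial^{(j)}b)(v)=\partial^{(j)}(b(v)),\qquad b^q(v)(t)=b(v)(t^q).
\end{equation}
For $g\in G^n$ we write $b(g)$ for $b(g^1-t,\dots,g^n-t)$. This extends by
continuity to $b\in\hat I_n$. It is compatible with the cosimplicial structures,
since the series $g(x+t)-x$ compose as the $g$ do. The \emph{$j$-point moments} of
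a measure $\mu$ are
\[
\mu(b_1\otimes\cdots\otimes b_j)=\int b_1(g)(x_1)\cdots b_j(g)(x_j)\,d\mu(g).
\]
They are morphisms from $\cM_\theta$ to $\underline{T_j}$. The \emph{diagonal
filtration} consists of the simplicial subobjects
$\cF_{j,\theta}\subset\cM_\theta$ on which the total mass and all moments with at
most $j$ points vanish.

Let $F_i$ act on $\hat I_n^{\otimes j}$ by raising the $i$th factor to the $q$th
power. For $j\ge1$, let $\cH_{j,\theta}$ be the simplicial object of maps
$\mu\in\Hom_\sD(\hat I_\bullet^{\otimes j},\cT_j)$ which commute with all $F_i$ and
satisfy
\begin{equation}\label{eq:level}
\mu\bigl(\hat I^{\,d_1}\otimes\cdots\otimes\hat I^{\,d_j}\bigr)\subset
x_1^{d_1\theta L}\cdots x_j^{d_j\theta L}\,\cT_j\qquad(d_1,\dots,d_j\ge1).
\end{equation}

\begin{prop}\label{prop:layers}
The $j$-point moments induce isomorphisms
\[
\cF_{j-1,\theta}/\cF_{j,\theta}\simeq(\cH_{j,\theta})^{\Sigma_j},
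\]
compatible with the change of $\theta$. The Tate cohomology of $\Sigma_j$ with
coefficients in each term of $\cH_{j,\theta}$ is zero, and
$\bigcap_j\cF_{j,\theta}=0$.
\end{prop}

\begin{proof}
These statements can be checked in a fixed simplicial degree $n$. Write
$g^\alpha=t+t^{\theta L}v^\alpha$. For $b$ homogeneous of degree $d$ we have
$b(g)=t^{d\theta L}b(v)$ when $L$ is large. So we may use the moments of $v$ in
place of those of $g$. A map satisfying \eqref{eq:level} is determined by its
restriction to $I_n^{\otimes j}$. Dividing by the monomials in \eqref{eq:level}
therefore identifies $\cH_{j,\theta}$ with the object $\cH$ of all
$\sD^{\otimes j}$-linear maps $I_n^{\otimes j}\to\cT_j$ which commute with the
$F_i$.

\emph{Step 1: the map.}
By \eqref{eq:jets}, the restriction to $x_i=x_l^{q^a}$ of any Hasse derivative of a
$j$-point moment is a $(j-1)$-point moment. The restriction to $x_i=0$ vanishes
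because of the limit over $B$ in $\cM_\theta$. So on $\cF_{j-1,\theta}$ the
$j$-point moments vanish to all orders along $\Delta$. By exactness of
$N\mapsto\underline N$ they take values in $\cT_j$. We get a map
$\cF_{j-1,\theta}\to\cH^{\Sigma_j}$ with kernel $\cF_{j,\theta}$.

\emph{Step 2: a filtration of the source.}
Filter $\cM_\theta$ by the annihilators of the functions of polynomial degree $<d$
in $v$. The spaces $\Fun_{\le CL}$ are cofinal with the spaces of polynomials of
bounded degree in the first $CL$ coefficients of $v$. So the filtration is
complete. Let $\overline{\Sym}{}^d$ be the quotient of $\Sym^d$ by the ideal of
$q$th powers, and let $N_d$ be the dual of $\overline{\Sym}{}^dU_n$. Explicitly,
$N_d$ consists of the $\Sigma_d$-invariant elements
\[
f\in k[[y_1,\dots,y_d]]\otimes(k^n)^{\otimes d}
\]
whose components with $\alpha_1=\dots=\alpha_q$ vanish on $y_1=\dots=y_q$. It is a
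finite module on $\Div^d=\Spec k[[y_1,\dots,y_d]]^{\Sigma_d}$, the space of divisors
of degree $d$. The map $\mu\mapsto\int v(y_1)\otimes\cdots\otimes v(y_d)\,d\mu$
gives
\[
\gr^d\cM_\theta\simeq N_d(-Z_0),\qquad Z_0=\{y_1\cdots y_d=0\}.
\]

\emph{Step 3: a filtration of the target.}
Let $\Phi_d\subset I_n^{\otimes j}$ be spanned by the monomials for which the base
$q$ digits of all the exponents add up to at most $d$. It is stable under
$\sD^{\otimes j}$ and the $F_i$. Filter $\cH$ by the annihilators of the
$\Phi_{d-1}$. This filtration is complete. By \eqref{eq:jets}, each
$(u_i^\alpha)^{q^a}(v)$ is linear in $v$, so the map of Step 1 is filtered.

By an \emph{array with $j$ rows} we mean a family $\mathbf d=(d_{ia})$ of
non-negative integers, indexed by $1\le i\le j$ and $a\ge0$, with sum $d$ and with
all $d_{i0}>0$. Put
\[
B_{\mathbf d}=\bigotimes_{i,a}\bigl(\overline{\Sym}{}^{d_{ia}}U_n\bigr)^{(ea)}.
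\]
Then $\Phi_d/\Phi_{d-1}$ is freely generated under the $F_i$ by the
$\sD^{\otimes j}$-module $\bigoplus_{\mathbf d}B_{\mathbf d}$. To extend an element
of $\cH$ from $\Phi_{d-1}$ to $\Phi_d$ is therefore to extend it
$\sD^{\otimes j}$-linearly to the preimage of this sum. Lemma \ref{lem:test}(a)
gives
\[
\gr^d\cH=\prod_{\mathbf d}\Hom_\sD(B_{\mathbf d},\cT_j).
\]

\emph{Step 4: Taylor expansion.}
Let $\Div^{\mathbf d}$ be the completed product of the $\Div^{d_{ia}}$, and let
$N_{\mathbf d}$ be the external product of the $N_{d_{ia}}$. Let
$W_{\mathbf d}\subset\Div^{\mathbf d}$ be the image of the finite map
$x\mapsto(d_{ia}[x_i^{q^a}])_{i,a}$ from $\Spec T_j$. Let $Z_j\subset\Div^d$ be the
union of $Z_0$ and of the images of the $W_{\mathbf d}$, under addition of
divisors, for all arrays with at most $j$ rows. For an array with $j$ rows, the
preimage of $Z_{j-1}$ in $\Spec T_j$ is $\Delta$. We claim that Taylor expansion
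gives
\begin{equation}\label{eq:taylor}
\varprojlim_B\,(N_{\mathbf d}/I_{W_{\mathbf d}}^BN_{\mathbf d})(-Z_{j-1})
\simeq\Hom_\sD(B_{\mathbf d},\cT_j).
\end{equation}
First replace each $\overline{\Sym}$ by the tensor power. The module which results
from $B_{\mathbf d}$ is free over $\sD^{\otimes j}$. A basis is formed by the
monomial tensors whose first factor in each row is some $u_0^\alpha$; here we use
$d_{i0}>0$. So the right side is the object of all normal Taylor coefficients of a
series in $y_1,\dots,y_d$ along the smooth subscheme where the variables of the
block $(i,a)$ equal $x_i^{q^a}$. This is the left side. Passing back to
$\overline{\Sym}$ imposes, on both sides, the symmetry and vanishing conditions of
Step 2 within each block. These are kernels of maps of finite modules on
$\Div^{\mathbf d}$, so they commute with our exact functors. This proves
\eqref{eq:taylor}. By \eqref{eq:jets}, the graded map of Step 1 is induced by the
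inclusions $N_d\subset N_{\mathbf d}$.

\emph{Step 5: conclusion.}
Fix a finite $\Sigma_j$-stable set of arrays with $j$ rows, and let $W\subset\Div^d$
be the union of the images of the $W_{\mathbf d}$. Remove a sufficiently large
finite union of components of $Z_{j-1}$. The points $x_i^{q^a}$ which occur are
then distinct. So $\Div^{\mathbf d}\to\Div^d$ is \'etale along $W_{\mathbf d}$, and
there it pulls $N_d$ back to $N_{\mathbf d}$. Moreover, the divisor
$\sum d_{ia}[x_i^{q^a}]$ determines the pair $(\mathbf d,x)$ up to a unique
element of $\Sigma_j$. Hence the formal neighbourhoods of the $W_{\mathbf d}$ form
a $\Sigma_j$-torsor over the formal neighbourhood of $W$. Passing to the limit over
the finite sets of arrays, we find that $\gr^d\cH$ has no Tate cohomology and that
\[
(\gr^d\cH)^{\Sigma_j}=\varprojlim_{W,B}\,(N_d/I_W^BN_d)(-Z_{j-1})
=N_d(-Z_{j-1})/N_d(-Z_j).
\]
Assume by induction that $\gr^d\cF_{j-1,\theta}=N_d(-Z_{j-1})$ for $d\ge1$. Then the
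map of Step 1 is surjective on graded pieces, hence surjective, and
$\gr^d\cF_{j,\theta}=N_d(-Z_j)$. Finally $Z_d=\Div^d$, so the $\cF_{j,\theta}$ have
zero intersection.
\end{proof}

\subsection{Homology of the layers}

\paragraph{A resolution.}
Let $\cH'_{j,\theta}$ be defined like $\cH_{j,\theta}$, but with \eqref{eq:level}
imposed only when the $d_i$ are powers of $q$. Then
\[
\cH_{j,\theta}\subset\cH'_{j,\theta}\subset\cH_{j,\theta/q},
\]
so the two direct systems define the same ind-object.

Let $P_1,\dots,P_j$ be sequences of $\sD$-modules with commuting maps $\varphi$ and
$\rho$ as in a tower; for the moment $\rho$ need not be locally nilpotent. Put
\[
\Theta_{\theta_1,\dots,\theta_j}(P_1,\dots,P_j)=\varprojlim_{a_1,\dots,a_j}
\Hom_\sD\Bigl(\bigotimes_iP_{i,a_i},\ \prod_ix_i^{q^{a_i}\theta_iL}\cdot\cT_j\Bigr).
\]
The transition maps are $\mu\mapsto F_i^{-1}\circ\mu\circ\varphi_i$. By Lemma
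\ref{lem:test} they are well defined, and $\Theta$ is exact in each argument. It
vanishes if some $P_{i,\infty}$ is zero. There are two commuting maps which replace
$\theta_i$ by $\theta_i/q$: the inclusion $\iota_i$, and the precomposition
$\rho_i$ with $\rho$ in the $i$th argument. The differences $\rho_i-\iota_i$ form a
cube starting at $\Theta_{\theta,\dots,\theta}$. Let $\Kos_\theta(P_1,\dots,P_j)$ be
its total complex, placed in cohomological degrees $0,\dots,j$. On this complex
$\iota_i$ is homotopic to $\rho_i$.

\begin{lem}\label{lem:resolution}
Let $Q_a=\hat I_\bullet/\hat I_\bullet^{\,q^a}$. Then $\Kos_\theta(Q,\dots,Q)[j]$ is
a left resolution of $\cH'_{j,\theta}$, naturally in $\theta$.
\end{lem}

\begin{proof}
Put $X_a=\hat I_\bullet^{\,q^a}$ and $Y_a=\hat I_\bullet$, with $\rho$ the inclusion
and the identity respectively. So $0\to X\to Y\to Q\to0$ is exact. By definition
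$H^0\Kos_\theta(X,\dots,X)=\cH'_{j,\theta}$.

If $P_i=Y$, then $\rho_i$ is invertible. The operator $\rho_i^{-1}\iota_i$ is
topologically nilpotent, because its $m$th power has values divisible by
$x_i^{q^m\theta_iL}$. So $\rho_i-\iota_i$ is invertible and $\Kos_\theta$ is acyclic.
Replacing $X$ by $Q$ in one argument after another, we get a quasi-isomorphism
between $\Kos_\theta(X,\dots,X)$ and $\Kos_\theta(Q,\dots,Q)[j]$. The first complex
lies in degrees $\ge0$ and the second in degrees $\le0$.
\end{proof}

\paragraph{The first layer.}
For a tower $P$ put
$\Xi_\theta(P)=\operatorname{coker}\bigl(\rho-\iota\colon
\Theta_\theta(P)\to\Theta_{\theta/q}(P)\bigr)$.

\begin{lem}\label{lem:xi}
The contravariant functor $\Xi_\theta$ is exact, turns unions into limits, and
vanishes only when $P_\infty=0$. The transition map
$\Xi_\theta(P)\to\Xi_{\theta/q^m}(P)$ has the same kernel as the surjection
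$\Xi_\theta(P)\to\Xi_\theta(\rho^mP)$. Further,
$H_n(\cH'_{1,\theta})=\Xi_\theta(\sP^n)$.
\end{lem}

\begin{proof}
The functor $\Theta$ turns unions into limits, and so does $\Xi$. The map
$\rho-\iota$ is injective if $\rho=0$ on $P$. It is then injective for all $P$,
because $P=\bigcup\ker\rho^m$. So $\Xi_\theta$ is exact, and the last assertion
follows from Lemma \ref{lem:resolution}. The transition map is induced by
$\iota^m$, or equivalently by $\rho^m$. Since $\Xi_{\theta/q^m}(P)$ is $\Xi_\theta$
of the shifted tower $(P_{a+m})_a$, exactness gives the statement about its kernel.

Suppose that $P_\infty\ne0$. By exactness we may assume that $\rho=0$, that the
maps $\varphi$ are injective and that $P_a\ne0$. Then $\Xi_\theta(P)$ surjects onto
\[
\Hom_\sD\bigl(P_a,\ x^{wL}\cT_1/x^{qwL}\cT_1\bigr),\qquad w=q^{a-1}\theta.
\]
This is an exact functor of $P_a$. It is nonzero on the trivial module, as the
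monomials $x^{wL+p^s}$ show. Every nonzero graded $\sD$-module has a trivial
subquotient.
\end{proof}

\paragraph{The higher layers.}

\begin{prop}\label{prop:reduction}
Let $n\ge1$ and suppose that $\rho$ is nilpotent on $\sP^i$ for $0<i<n$. Then the
one-point moments give an isomorphism of ind-objects, indexed by $\theta\to0$,
\[
\{H_n(\cM_\theta)\}\ \simeq\ \{\Xi_\theta(\sP^n)\}.
\]
\end{prop}

\begin{proof}
The object $\cH_{j,\theta}$ is the diagonal of a $j$-fold simplicial object which
vanishes whenever one of the degrees is $0$. By the Eilenberg--Zilber theorem,
$H_i(\cH_{j,\theta})=0$ for $i<j$.

Let $j\ge2$. By exactness of $\Theta$, the homology of $\Theta(Q,\dots,Q)$ in
degree $i\le n$ is the sum of the $\Theta(\sP^{i_1},\dots,\sP^{i_j})$ with all
$i_l\ge1$ and $\sum i_l=i$. Here $i_1<n$, so a power of $\rho_1$ kills this
homology. A larger power kills the homology of the total complex of
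$\Kos_\theta(Q,\dots,Q)[j]$ in degrees $\le n$. As $\rho_1$ is homotopic to
$\iota_1$, Lemma \ref{lem:resolution} shows that the system $H_i(\cH_{j,\theta})$
is negligible for $i\le n$.

By Proposition \ref{prop:layers}, $\cF_{j-1,\theta}/\cF_{j,\theta}$ computes the
homotopy coinvariants of $\Sigma_j$ on $\cH_{j,\theta}$. So it inherits both
properties. The first one gives $H_i(\cF_{n,\theta})=0$ for $i\le n$, since the
filtration is separated and cofiltered limits are exact. The second one then shows
that $H_i(\cF_{1,\theta})$ is negligible for $i\le n$. We conclude by the long exact
sequence of $\cF_{1,\theta}\subset\cF_{0,\theta}$ and Lemma \ref{lem:xi}, noting
that $H_n(\cF_{0,\theta})=H_n(\cM_\theta)$.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

\subsection{Finite quotients}

\begin{lem}\label{lem:weight}
Let $2\le m\le l$ and $w\ge nql$. Then the inclusion of the cochains of weight
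$\le w$ into all cochains of $G_m/G_l$ is an isomorphism on $H^n$.
\end{lem}

\begin{proof}
The associated graded of the weight filtration is the cochain complex of the
$q$-Frobenius kernel of the algebraic group $G_m/G_l$. Filter this complex by powers
of the augmentation ideal and use \eqref{eq:vector}. The coordinates have weights
$<l$, so the cohomology in degrees $\le n$ has weights $\le nql$.
\end{proof}

For $a\in q^{\mathbb Z}$, let $h^n(a)$ be the ind-object of $\cV$ formed by the
sequences $(H^n(G_{aL}/G_{bL}))_L$ as $b\to\infty$. By Lemma \ref{lem:weight} and the
inclusions $G_{q\theta L}\subset G_{\theta L+B}\subset G_{\theta L}$, the restriction
maps factor as
\[
h^n(\theta)\longrightarrow H_n(\cM_\theta)^*\longrightarrow h^n(q\theta)
\longrightarrow H_n(\cM_{q\theta})^*.
\]
Consider the following statements, in which all constants are powers of $q$.
\begin{itemize}
\item[$(\mathrm N_n)$] $\rho$ is nilpotent on $\sP^n$.
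\item[$(\mathrm E_n)$] The system $H_n(\cM_\theta)$ is negligible. Equivalently,
rescaling $L$, there is $\kappa$ such that all the maps $h^n(a)\to h^n(\kappa a)$
vanish.
\item[$(\mathrm W_n)$] For every $C\ge1$ there are $\theta\le1$ and $C'\ge C$ such
that $H^n(G_{\theta L}/G_{CL})\to H^n(G_L/G_{C'L})$ is zero for all large $L$.
\end{itemize}
In $(\mathrm W_n)$ the constant $\theta$ is allowed to depend on $C$. The next lemma
removes this dependence.

\begin{lem}\label{lem:window}
Assume $(\mathrm W_n)$.
\begin{itemize}
\item[(a)] If $(\mathrm E_i)$ holds for $0<i<n$, then $(\mathrm E_n)$ holds.
\item[(b)] If part (a) of the Main Theorem holds in degrees $0<i<n$, then it holds
in degree $n$, and $H^n(G_L)$ is finite for large $L$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Choose $\kappa$ which works for all $0<i<n$. For $b\ge1$, let $X_b\subset h^n(1)$
be the image of $H^n(G_L/G_{bL})$, and let $Y_b$ be the kernel of
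$h^n(1)\to h^n(b)$. They are the steps $F^n$ and $F^1$ of the Hochschild--Serre
filtration for $G_{bL}\subset G_L$. The map from this spectral sequence to that of
$G_{\kappa bL}\subset G_L$ is zero on the rows $0<i<n$. Applying this $n-1$ times,
we get
\[
Y_b\subset X_{\kappa^{n-1}b}.
\]
Take $C=q\kappa^{n-1}$ in $(\mathrm W_n)$ and replace $L$ by $bL$ there. This gives
$X_{Cb}\subset Y_b$ whenever $\theta b\ge1$. Hence $X_{Cb}\subset X_{Cb/q}$ for these
$b$. The $X_b$ exhaust $h^n(1)$, so $h^n(1)=X_{C/\theta}=Y_{1/\theta}$.

(b) Repeat the argument for a fixed large $L$, with $H^i(G_{bL})$ in place of
$h^i(b)$. Only one value of $C$ is used, so the required bound on $L$ is uniform. We
find that $H^n(G_L)$ is inflated from a finite quotient and restricts to zero on
$G_{L/\theta}$. Every $G_m$ contains such a $G_L$ with $L/m$ bounded, which gives
the statement for all $m$.
\end{proof}

\subsection{The induction}

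\begin{thm}\label{thm:induction}
The statements $(\mathrm W_n)$, $(\mathrm E_n)$ and $(\mathrm N_n)$ hold for all
$n\ge1$.
\end{thm}

\begin{proof}
Assume them in all degrees $0<i<n$, and write $\sP=\sP^n$. Propositions
\ref{prop:divisible} and \ref{prop:reduction} apply. Let $m_0$ be the exponent in the
first of them. By the second, for all small $\theta$ there are compatible maps
\[
\sigma_\theta\colon\Xi_1(\sP)\longrightarrow H_n(\cM_\theta)
\]
with two properties. The transition map $H_n(\cM_1)\to H_n(\cM_\theta)$ is the
composite of the one-point moment map with $\sigma_\theta$. And for each $m$, the
map $\sigma_\theta$ factors through $\Xi_{q^{-m}}(\sP)$ once $\theta$ is small
enough.

Fix $C$, and consider the constant objects
$\cW_\theta=(H_n(G_{\theta L}/G_{CL}))_L$. Let $\bar\sigma_\theta$ be the composite
of $\sigma_\theta$ with the map $H_n(\cM_\theta)\to\cW_\theta$ given by Lemma
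\ref{lem:weight}. The object $\Xi_1(\sP)$ is the cofiltered limit of the $\Xi_1(P)$
over the finitely generated subtowers $P\subset\sP$. So one of the maps
$\bar\sigma_\theta$ factors through some $\Xi_1(P)$, and then so do all those with
smaller $\theta$.

By Proposition \ref{prop:divisible}, choose $m$ such that $\rho^{m_0}$ kills
$P'=P\cap\rho^m\sP$. For small $\theta$ the map $\bar\sigma_\theta$ also factors
through $\Xi_1(\rho^m\sP)$, by Lemma \ref{lem:xi}. Since $\Xi_1$ is exact, it factors
through $\Xi_1(P')$. By the same lemma the transition map
$\Xi_{q^{m_0}}(P')\to\Xi_1(P')$ is zero. It follows that
\[
H_n(\cM_{q^{m_0}})\longrightarrow\cW_\theta
\]
is zero. Dually, $H^n(G_{\theta L}/G_{CL})$ maps to zero in $h^n(q^{m_0+1})$. As $m_0$
does not depend on $C$, this is $(\mathrm W_n)$ after rescaling $L$.

Lemma \ref{lem:window}(a) now gives $(\mathrm E_n)$. By Proposition
\ref{prop:reduction} the system $\Xi_\theta(\sP)$ is negligible. So
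$\Xi_1(\rho^m\sP)=0$ for some $m$, and Lemma \ref{lem:xi} gives $(\mathrm N_n)$.
\end{proof}

\paragraph{End of the proof.}
Passing from $\mathbb F_p$ to $k$ only extends scalars in cohomology. Part (a) of
the Main Theorem follows by induction on $n$ from Theorem \ref{thm:induction} and
Lemma \ref{lem:window}(b). The same lemma shows that $H^i(G_L)$ is finite for
$i\le n$ and large $L$. An open subgroup $U\subset\Aut k[[t]]$ contains such a $G_L$
as a normal subgroup of finite index. The Hochschild--Serre spectral sequence shows
that $H^n(U)$ is finite. This proves part (b).\qed

\end{document}
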